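# Rectangle Counting Over Streams in Optimal Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Counting the points of a stream that fall in a rectangle chosen at query time is the two-dimensional version of the quantile problem. When all $n$ points of a $U\times U$ grid are available offline, an additive error of $\epsilon n$ costs $\Theta(\epsilon^{-1}(\log^2\epsilon^{-1}+\log U))$ bits. Known streaming algorithms need asymptotically more.

This paper closes the gap. We give a randomized one-pass algorithm that meets the offline bound for every arrival order, apart from counters for the stream length. Its comparison-based version stores $O(\epsilon^{-1}\log\epsilon^{-1})$ weighted points, which is also optimal. Summaries made of input points were known to reach only $O(\epsilon^{-1}\log^{3/2}\epsilon^{-1})$ points, even offline. The main tool is a hierarchy of counter overflows whose height trades bias against variance.

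## 1 Introduction

Many monitoring tasks concern two attributes at once. An operator may ask how many packets travelled between two address ranges, or how many requests were both large and slow. Each such question counts the points in an axis-parallel rectangle. The rectangle is rarely known while the data arrives, so a small summary has to serve all rectangles.

In one dimension this is the quantile problem, for which optimal streaming summaries are known [8, 10]. In the plane, only the offline problem has been resolved. Wei and Yi [20] gave matching bounds on the number of bits, but their structure is built from the medians and quantiles of the final point set. Streaming algorithms instead keep a low-discrepancy subset of the input [2, 4, 11, 19] or an adaptive partition [9], and all of them use more space. To our knowledge, it has remained open whether a single pass can match the offline bound.

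We show that it can. Our halving step resembles an idea that Ben Basat, Friedman and Shahout [5] used for frequency queries over time intervals. They write one record whenever a flow's counter reaches a multiple of a block size, and index the records in a hierarchy with an adjustable number of levels. The error of a prefix count is then the counter's residual, no matter how long the prefix is. In this analogy, we treat the $y$-axis as time and ranges of $x$-values as flows. With a block size of two, logging overflows halves a planar point set.

### Contributions

Throughout, $L=\log(1/\epsilon)$. Table 1 summarizes the results.

| Summary | One pass | Stored points | Bits |
|---|---|---|---|
| Suri, Tóth and Zhou [19] | yes | $O(\epsilon^{-1}L^5)$ | $O(\epsilon^{-1}L^5\log U)$ |
| Best known subset [16] | offline | $O(\epsilon^{-1}L^{3/2})$ | $O(\epsilon^{-1}L^{3/2}\log U)$ |
| Wei and Yi [20] | offline | not a point set | $O(\epsilon^{-1}(L^2+\log U))$ |
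| **BOT (this paper)** | **yes** | $O(\epsilon^{-1}L)$ | $O(\epsilon^{-1}(L^2+\log U))$ |
| Lower bound ([20], Section 7) | either | $\Omega(\epsilon^{-1}L)$ | $\Omega(\epsilon^{-1}(L^2+\log U))$ |

*Table 1: Summaries that answer all rectangles within $\epsilon n$. The one-pass rows omit $O(\log n)$ bits for counting the stream.*

We first present a deterministic strawman, ALT, which halves a point set by logging overflows in a binary tree. One halving has optimal error, but the errors of repeated halvings add up.

We then isolate an auxiliary problem, *low-bias halving*, and reduce rectangle counting to it. The reduction does not need unbiased halving. It needs only a bias that can be lowered at a polynomial cost in variance.

Our main algorithm, the Balanced Overflow Tree (BOT), provides this tradeoff. It handles $g$ levels of the tree in one step, which divides the bias bound by $g$. The stream summary uses small $g$ for heavy points and large $g$ for light ones.

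Last, we shorten the stored coordinates to obtain the optimal number of bits. The bit lower bound that we match is Wei and Yi's, and our contribution is the upper bound.

**Paper roadmap.** Section 2 reviews earlier work and Section 3 defines the problem. Section 4 describes ALT. Section 5 gives the auxiliary problem and the reduction, and Section 6 presents BOT. Section 7 shows optimality, Section 8 gives applications, and Section 9 lists what remains open.

## 2 Related Work

Greenwald and Khanna [7] gave the classical deterministic quantile summary. Karnin, Lang and Liberty [10] obtained an optimal randomized one from buffers whose capacities shrink with the weight of their items. Our reduction uses their layout, fed by a sampler as in [15]. Gupta, Singhal and Wu [8] gave a bit-optimal deterministic summary based on an eager variant of the q-digest [18]. Section 6.3 uses a randomized form of that variant.

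In the plane, the standard summary is an $\epsilon$-approximation, that is, a subset of the input with nearly the right share of every rectangle. Such subsets can be maintained in streams and under merging [2, 4, 19]. Karnin and Liberty [11] give a general conversion from discrepancy bounds to streaming summaries. The best discrepancy bound for rectangles is Nikolov's $O(\log^{3/2}m)$ for $m$ points [16], so this route has not gone below $\epsilon^{-1}L^{3/2}$ points. Streams with deletions are a separate problem; see [6] for recent work.

The closest work is that of Wei and Yi [20]. They split the points recursively at the median $x$-value and store approximate $y$-quantiles at every node, each encoded relative to its parent. A query loses a fixed amount at each level of one root-to-leaf path. ALT has the same error pattern and can be viewed as a point-set form of their structure. Rebuilding such a structure spends a constant fraction of the error budget, which is the obstacle to using it on a stream.

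Overflow logs appear in Lee and Ting's sliding window algorithm [13]. The combination with a $k$-level hierarchy is from [5], where $k$ trades space against query time.

Finally, BOT needs random signs that keep all prefix sums of a vector sequence small. Liu, Sah and Sawhney [14] introduced stationary walks for this purpose, and Kulkarni, Reis and Rothvoss [12] obtained optimal guarantees. The device of coupling three such walks is, to our knowledge, due to Aden-Ali [1]. We prove the simple discrete variant that we need.

## 3 Preliminaries

A stream is a sequence of points in the product of two ordered axes. It is fixed independently of the algorithm's coins, and its length $n$ is not known in advance. The algorithm supports two operations:

- **Add**$(p)$: append the point $p$ to the stream.
- **RectQuery**$(R)$: estimate the number of stream points in the axis-parallel rectangle $R$.

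**Definition 1.** An algorithm solves $\epsilon$-*RectangleCount* if, for every stream and every $t$, the following holds with probability at least $1-\epsilon$. After $t$ insertions, the estimates of all rectangles are simultaneously within $\epsilon t$ of their true counts.

Logarithms are in base 2, and we assume that $\epsilon$ is below a small absolute constant. A *ray* is a downward closed subset of an axis, and a *quadrant* is a product of two rays. For a weighted multiset $P$, let $P(A)$ be its weight in $A$, and define

$$\operatorname{dist}(P,Q)=\sup_{\text{quadrants }A}|P(A)-Q(A)|.$$

The count of a rectangle is a signed sum of four quadrant counts. Hence $Q$ answers every rectangle of $P$ within $4\operatorname{dist}(P,Q)$. Our summaries are weighted point sets, and they answer a query with their weight in the rectangle.

| Symbol | Meaning |
|---|---|
| $N$ | size parameter of the summary, a power of two of order $L/\epsilon$ |
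| $D$ | depth of the tree used in one halving |
| $g$ | number of tree levels handled in one stage |
| $\chi_i$ | sign that selects the winner of pair $i$ |
| $S_t(u)$ | winners minus losers under node $u$ among the first $t$ pairs |
| $w_h,\ c_h$ | point weight and capacity of buffer $h$ |

*Table 2: Notation.*

**Exponential tails.** For a random variable $\xi$, let $\|\xi\|=\inf\{s>0:\mathbb E e^{|\xi|/s}\le2\}$. This is the usual Orlicz norm. It satisfies the triangle inequality for arbitrarily dependent variables and is monotone in $|\xi|$. Also, $\mathbb E|\xi|\le\|\xi\|$, and $\|\xi\|\le2$ when $|\xi|\le1$.

**Lemma 1.** *If $\|\xi\|\le s$ and $|\theta|\le1/s$, then $\mathbb Ee^{\theta\xi}\le\exp(\theta\,\mathbb E\xi+\theta^2s^2)$.*

*Proof.* Since $|\theta|s\le1$, we have $\sum_{k\ge2}|\theta\xi|^k/k!\le\theta^2s^2(e^{|\xi|/s}-1)$. Thus $\mathbb Ee^{\theta\xi}\le1+\theta\,\mathbb E\xi+\theta^2s^2$. ∎

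## 4 Strawman Algorithm

We begin with a procedure that turns $2m$ points into $m$ points of twice the weight. It takes an integer $g\ge1$ and a rule for choosing signs. ALT and BOT differ in these two choices.

Let $D=\lceil\log 2m\rceil$. Assign the distinct $x$-values of the input, in order, to the first leaves of a complete binary tree of depth $D$. A point is *under* a node if its $x$-value belongs to a leaf of that node. The nodes at depths $0,g,2g,\ldots$ and the leaves are *active*. The *flows* of an internal active node are the active nodes immediately below it.

Each active node receives a list of pairs $(a_1,b_1),(a_2,b_2),\ldots$ of points under it, with

$$y(a_1)\le y(b_1)\le y(a_2)\le y(b_2)\le\cdots.$$

The root's list is the sorted input. A sign $\chi_i=\pm1$ declares one point of pair $i$ the *winner* and the other the *loser*. Each winner creates a pair in its own flow, and so plays the role of an overflow record for two arrivals. The record keeps the $x$-value of a loser from the same flow, for use at deeper levels.

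**Algorithm 1: Halve$(P,g)$**

```
sort P by y and give the consecutive pairs to the root
for each internal active node v, in order of depth:
    choose a sign χ_i for each pair (a_i, b_i) of v
    the winner of pair i is a_i if χ_i = +1, and b_i otherwise
    for each flow f of v:
        p_1, p_2, ... ← the winners under f, in list order
        q_1, q_2, ... ← the losers under f, in list order
        for each winner p_j:
            if q_j does not exist then q_j ← p_j
            append the pair (p_j, (x(q_j), y(p_j))) to the list of f
output one point from every pair at a leaf
```

Surplus losers are dropped. Every pair produces exactly one new pair, so the output $P'$ has $m$ points. Below the root, the two points of a pair share their $y$-value, and at a leaf they coincide. The procedure only compares coordinates, and it creates no new coordinate values.

A *stage* processes all active nodes of one depth, so there are $\lceil D/g\rceil$ stages. For a quadrant $A$, consider the number of points of $A$ in the current pairs. This number starts at $P(A)$ and ends at $2P'(A)$.

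The *counters* of an active node $v$ are its proper descendants down to and including its flows. For a counter $u$, let

$$S_t(u)=\sum_{i\le t}\chi_i\big(\mathbf 1[a_i\text{ under }u]-\mathbf 1[b_i\text{ under }u]\big).$$

The next lemma shows that a query sees the residual values of only a few counters, all at one node.

**Lemma 2.** *Fix a quadrant and the lists at the start of a stage. The stage changes the quadrant's count by $M+R$, where*

$$M=\sum_{u\in\mathcal U}S_t(u)+\beta\chi_{t+1},\qquad\text{and either }R=0\text{ or }|R|\le|S_t(f)|+1.$$

*Here $\mathcal U$ is a set of at most $g$ counters of one node $v$, $f$ is a flow of $v$, and $\beta\in\{0,1\}$. None of $v,t,\mathcal U,f,\beta$ depends on the stage's signs. In the last stage, $R=0$.*

*Proof.* Write the quadrant as $I\times J$. The $x$-values in $I$ occupy a prefix of the leaves. Call a node *cut* if this prefix contains some but not all of its leaves. Each depth has at most one cut node, and no leaf is cut.

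Consider a non-root node that is not cut. Each of its pairs is replaced by a pair with the same $y$-value under the same node, so its count does not change. Thus only one node $v$ matters: the root in the first stage, and the cut node in a later stage. If a later stage has no cut node, the change is zero.

Let $t$ be the number of pairs of $v$ whose two $y$-values both lie in $J$. These are the first $t$ pairs. The only other point whose $y$-value can lie in $J$ is $a_{t+1}$, if it exists.

First consider the flows of $v$ that lie entirely inside the prefix. Their old count is the number of their winners and losers with $y$-value in $J$. Their new count is twice the number of such winners. The change $M$ is therefore winners minus losers.

If these flows are all the flows of $v$, the first $t$ pairs contribute zero and we take $\mathcal U=\emptyset$. Otherwise they are covered exactly by at most $g$ disjoint counters, which form $\mathcal U$. In both cases $a_{t+1}$ contributes $\chi_{t+1}$ or nothing. This gives the formula for $M$.

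It remains to consider the cut flow $f$, if there is one. Suppose $f$ has $W$ winners and $\Lambda$ losers with $y$-value in $J$. These are prefixes of the two lists, so the change in $f$ is

$$R=\sum_{j\le W}\mathbf 1[x(q_j)\in I]-\sum_{j\le\Lambda}\mathbf 1[x(q_j)\in I].$$

Hence $|R|\le|W-\Lambda|\le|S_t(f)|+1$. In the last stage the flows are leaves, so no flow is cut. ∎

ALT uses $g=1$, so each node has two flows. Among the pairs with one point in each flow, it lets the left and right flows win alternately. The other signs are arbitrary. Then $|S_t(f)|\le1$ for every $t$ and both flows, and Lemma 2 bounds the change in a stage by 4.

**Theorem 1.** *ALT maps any $2m$ points $P$ to $m$ points $P'$ with $\operatorname{dist}(P,2P')\le4\lceil\log 2m\rceil$, where $2P'$ gives each point weight two.*

To process a stream with ALT, keep a buffer of $2m$ points for each weight $1,2,4,\ldots$, and halve a full buffer into the next one. After $t$ insertions, each weight has contributed error $O(t\log m/m)$. There are up to $\log n$ weights, so this method loses a logarithmic factor in accuracy and another in space.

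In one dimension, such losses are avoided by making the halving unbiased, so that errors cancel [10]. That remedy is not directly available here. A random point set whose expectation is $P$ must be supported on $P$, and for subsets only the bound of [16] is known. We therefore look for halvings with small but nonzero bias.

## 5 Low-Bias Halving

This section defines the auxiliary problem and shows that solving it suffices.

### 5.1 The Halving Problem

Fix the constant $B=600$.

**Definition 2.** A *$g$-halver* is a randomized procedure that maps a multiset $P$ of $2m$ points to a multiset $P'$ of $m$ points, using only coordinate values that occur in $P$. For every quadrant $A$, the error $\Delta=2P'(A)-P(A)$ must satisfy

$$\mathbb Ee^{\theta\Delta}\le\exp\!\Big(D\big(B|\theta|/g+B^2\theta^2g^4\big)\Big)\qquad\text{for }|\theta|\le\frac1{Bg^2},\tag{1}$$

where $D=\lceil\log 2m\rceil$.

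The linear term allows a bias of $O(D/g)$, and the quadratic term allows a variance of $O(Dg^4)$.

### 5.2 A Reduction to $\epsilon$-RectangleCount

Assume that we have a $g$-halver for every $g$. We first build an *instance* that accepts at most $n$ points, where $n\ge N$ is a power of two. It has buffers $0,1,\ldots,H$, with $H=\min\{\log N,\log(n/N)\}$. Points in buffer $h$ have weight

$$w_h=\frac{n}{N2^h}.$$

For $h\ge1$, the buffer's capacity and halving parameter are

$$c_h=2\Big\lceil\frac N{2h^2}\Big\rceil,\qquad g_h=h^4.$$

Buffer 0 is never halved.

**Algorithm 2: An instance of capacity $n$**

```
Add(p):
    keep a uniformly random point of the current block of w_H inputs
    if the block is complete, Insert(that point, H) and start a new block

Insert(p, h):
    append p to buffer h
    if h ≥ 1 and buffer h holds c_h points:
        apply a g_h-halver to buffer h and empty the buffer
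        Insert(q, h−1) for each output point q
```

The *contents* of the instance are the buffered points together with the sample of the incomplete block. That sample is weighted by the block's current size. The total weight always equals the number of inputs, so buffer 0 holds at most $N$ points. Since $\sum_hc_h=O(N)$, the instance holds $O(N)$ points.

To handle an unknown stream length, use instances of capacities $n_i=2^in_0$, where $n_0\ge N$ is a power of two. When a point arrives and instance $i$ is full, start instance $i+1$. Feed it the contents of instance $i$, presenting a point of weight $w$ as $w$ copies. Then discard instance $i$ and resume the stream. Every instance uses fresh coins, and at most two exist at once.

### 5.3 Theoretical Analysis

**Lemma 3.** *There is an absolute constant $C$ such that the following holds for $N\ge32$. If an instance of capacity $n$ receives a fixed input $P$, then its contents $Q$ satisfy*

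$$\operatorname{dist}(P,Q)\le Cn\frac{\log N}N$$

*with probability at least $1-N^{-2}$.*

*Proof.* Fix a quadrant $A$ and let $E=Q(A)-P(A)$. This is the sum of the sampling errors and of a term $w_h\Delta$ for each halving in buffer $h$. Set

$$\alpha=\min_{h\ge1}\frac{2^h}{Bh^8}>0,\qquad\theta=\pm\frac{\alpha}{w_0}.$$

*Sampling.* If $w_H=1$, there is no sampling error. Otherwise $H=\log N$, and there are at most $N^2$ blocks. Their errors are independent and have mean zero, and each lies in an interval of length $w_H=w_0/N$. By Hoeffding's lemma, they contribute at most $\alpha^2/8$ to $\ln\mathbb Ee^{\theta E}$.

*Halving.* The schedule of halvings depends only on the number of inputs. A halving in buffer $h$ consumes weight $c_hw_h$, and at most $n$ weight ever enters that buffer. So the buffer is halved at most $n/(c_hw_h)\le h^22^h$ times.

Reveal the sampler's coins first, and then the halvings in order. Given the past, the input to each halving is fixed. We have $D\le\log N$, because $c_h\le N$. We also have $|\theta|w_h=\alpha2^{-h}\le1/(Bg_h^2)$. Thus (1) applies to every halving, and

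$$\ln\mathbb Ee^{\theta E}\le\frac{\alpha^2}8+\log N\sum_{h\ge1}h^22^h\left(\frac{B\alpha}{2^hh^4}+\frac{B^2\alpha^2h^{16}}{4^h}\right).$$

The summand equals $B\alpha/h^2+B^2\alpha^2h^{18}/2^h$, so the series converges. The right side is therefore at most $C_1\log N$ for an absolute constant $C_1$. By Markov's inequality,

$$\Pr\big[\,|E|>(C_1+5)\,w_0\log N/\alpha\,\big]\le2e^{-5\log N}\le2N^{-7}.\tag{2}$$

*All quadrants.* On each axis, take the input coordinates of ranks $w_0,2w_0,\ldots$. Form the open and closed rays ending at these values, and add the empty ray and the whole axis. This gives at most $2N+2$ rays per axis. Every ray lies between two of them whose difference contains at most $w_0$ input points.

By (2), with probability at least $1-2(2N+2)^2N^{-7}\ge1-N^{-2}$, all products of the chosen rays have error $O(w_0\log N)$. Both $P$ and $Q$ have nonnegative weights. Sandwiching an arbitrary quadrant between two chosen ones therefore adds at most $2w_0$ to the error. Since $w_0=n/N$, the lemma follows. ∎

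The next lemma is stated with some slack, because we will use it twice.

**Lemma 4.** *Let $N\ge32$. Suppose that each instance of capacity $n$, on each fixed input, is within distance $\eta n$ of that input with probability at least $1-6N^{-2}$. Then at any time $t\ge n_0$, all rectangles are answered within $8t(2\eta+1/N)$ with probability at least $1-1/N$.*

*Proof.* Let instance $i$ be the current one, so $n_i\le2t$. Let $E_j$ be the distance between the true stream prefix and the contents of instance $j$. It is measured when that instance is full, or at time $t$ if $j=i$. Put $E_j=0$ for $j<0$.

The input of instance $j$ is the contents of instance $j-1$ followed by new stream points. This input is independent of the coins of instance $j$. If that instance succeeds, the triangle inequality gives $E_j\le E_{j-1}+\eta n_j$.

The last $\log N$ instances all succeed with probability at least $1-6N^{-2}\log N\ge1-1/N$. Moreover, $E_{i-\log N}\le n_i/N$ always holds, since it compares two sets of total weight at most $n_i/N$. Hence $E_i\le n_i/N+2\eta n_i$. Multiply by four to pass from quadrants to rectangles. ∎

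**Theorem 2.** *Given a $g$-halver for every $g$, the reduction solves $\epsilon$-RectangleCount while holding $O(L/\epsilon)$ points.*

*Proof.* Take $n_0=N$. The first instance stores its input exactly, which covers $t\le N$. For larger $t$, apply Lemmas 3 and 4 with $\eta=C\log N/N$. A sufficiently large $N=\Theta(L/\epsilon)$ makes the error at most $\epsilon t$ and the failure probability at most $\epsilon$. ∎

## 6 Improved Algorithm

BOT runs Algorithm 1 with a general $g$. By Lemma 2, it suffices to choose signs that make $M$ centered and keep $R$ of constant size. We first construct the signs.

### 6.1 Balanced Signs

**Lemma 5.** *Give each coordinate $u$ a rate $\gamma_u\in(0,1)$. Let $z_1,z_2,\ldots$ be fixed vectors with entries in $\{-1,0,1\}$, such that $\sum_u\gamma_u|z_i(u)|\le1/4$ for every $i$. There are random signs $\chi_i$ with $\mathbb E\chi_i=0$ and*

$$\Big\|\sum_{i\le t}\chi_iz_i(u)\Big\|\le\frac{18}{\gamma_u}\qquad\text{for all }t\text{ and }u.$$

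*Proof.* Let $\pi$ be the distribution on integer vectors with

$$\pi(Z)\propto\prod_u(1-\gamma_u)^{|Z(u)|}.$$

Under $\pi$, we have $\Pr[|Z(u)|>a]\le2e^{-\gamma_ua}$ for all $a\ge0$. Integrating gives $\mathbb Ee^{\gamma_u|Z(u)|/3}\le2$, so $\|Z(u)\|\le3/\gamma_u$.

Draw three vectors $Z^1,Z^2,Z^3$ from $\pi$. To process $z=z_i$, define the Metropolis probabilities

$$p_r^{\pm}=\frac13\min\Big\{1,\frac{\pi(Z^r\pm z)}{\pi(Z^r)}\Big\},\qquad r=1,2,3.$$

Each ratio is at least $1-\sum_u\gamma_u|z(u)|\ge3/4$, so $p_r^\pm\in[1/4,1/3]$. Let $T$ be the sum of these six numbers, and let $\tau=(T-1)/2\in[1/4,1/2]$. Draw $\sigma\in\{-1,0,1\}^3$ as follows:

- Each of the six vectors in $\{-1,1\}^3$ that contain both signs has probability $\tau/6$.
- The vector with $\pm1$ in position $r$ and zeros elsewhere has probability $p_r^\pm-\tau/2$.

These probabilities are nonnegative and sum to $\tau+T-3\tau=1$. In every outcome, $\chi_i=\sigma_1+\sigma_2+\sigma_3$ is $\pm1$. Update $Z^r\leftarrow Z^r+\sigma_rz$.

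Given the entire past, $\sigma_r=\pm1$ with probability exactly $p_r^\pm$. Thus each $Z^r$ on its own follows a Metropolis chain. The probability of being at $Z$ and stepping up is $\frac13\min\{\pi(Z),\pi(Z+z)\}$. This equals the probability of being at $Z+z$ and stepping down. So $Z^r$ remains distributed as $\pi$, and summing over $Z$ gives $\mathbb E\sigma_r=0$.

Finally, writing $Z^r_t$ for the value after $t$ steps,

$$\sum_{i\le t}\chi_iz_i=\sum_{r=1}^3(Z^r_t-Z^r_0).$$

Each of the six vectors on the right has law $\pi$, so the triangle inequality gives the claimed bound. ∎

### 6.2 Balanced Overflow Tree (BOT)

At each internal active node, BOT applies Lemma 5 with fresh coins. The coordinates are the node's counters, and pair $i$ gives the vector

$$z_i(u)=\mathbf 1[a_i\text{ under }u]-\mathbf 1[b_i\text{ under }u].$$

Flows get rate $1/16$, and all other counters get rate $1/(16g)$. A vector has at most two nonzero entries at each depth. Hence

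$$\sum_u\gamma_u|z_i(u)|\le\frac2{16}+\frac{2(g-1)}{16g}\le\frac14,$$

as Lemma 5 requires. The unequal rates matter because the bias of a stage depends only on a flow's counter, which stays of constant size for every $g$.

#### 6.2.1 Analysis

**Theorem 3.** *For every $g\ge1$, Algorithm 1 with these signs is a $g$-halver.*

*Proof.* Fix a quadrant and condition on the lists at the start of a stage. By Lemma 5, every $S_t(u)$ has mean zero and norm at most $288g$. For a flow, the norm is at most $288$. Lemma 2 then gives

$$\mathbb EM=0,\qquad\|M\|\le288g^2+2,\qquad\mathbb E|R|\le\|R\|\le290.$$

So the stage's change has norm at most $Bg^2$. Its mean is at most $B$ in absolute value, and is zero in the last stage.

There are at most $D$ stages, and fewer than $D/g$ of them precede the last one. Applying Lemma 1 to each stage, conditionally on the earlier ones, yields (1). ∎

Algorithm 1 uses $O(m)$ points and counters as workspace. Theorems 2 and 3 therefore give the first main result.

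**Theorem 4.** *Over arbitrary ordered axes, BOT solves $\epsilon$-RectangleCount while storing $O(\epsilon^{-1}\log\epsilon^{-1})$ weighted points. It accesses coordinates only through comparisons.*

### 6.3 Optimizations

Now let both axes be $\{0,\ldots,U-1\}$, where we may assume that $U$ is a power of two. Writing each coordinate in full would cost $\Theta(N\log U)$ bits. We reduce this with a second use of overflows.

**Short coordinates.** An instance of capacity $n$ keeps one binary trie for each axis. The leaves partition the axis into dyadic intervals, and initially there is a single leaf. Set

$$\mu=16\lceil\log(UN)\rceil,\qquad p=\frac{100\mu}{\epsilon n},\qquad K=\Big\lceil\frac{200\mu}\epsilon\Big\rceil.$$

We will only use capacities $n\ge100\mu/\epsilon$, so $p\le1$.

An arriving coordinate is replaced by the left endpoint of its leaf. The trie then tosses a coin with heads probability $p$. On heads, it splits that leaf in half, unless the leaf is a single value or $K$ splits have already occurred. The coin stands in for an overflow counter, so the leaves need no storage for counts. The rounded point is passed to Algorithm 2.

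**Lemma 6.** *With probability at least $1-4N^{-2}$, the rounded input is within distance $\epsilon n/50$ of the original input.*

*Proof.* Consider one axis. The expected number of heads is at most $100\mu/\epsilon$. By a Chernoff bound, there are more than $K$ heads with probability at most $N^{-2}$. Outside this event, the process agrees with one that has no limit on splits, and we analyze the latter.

Fix a threshold $X$. Rounding moves a coordinate across $X$ only if its leaf contains $X$ and is not a single value. Call such an arrival *relevant*. Relevance is determined before the arrival's coin is tossed. Each relevant heads deepens the leaf of $X$, so there are at most $\log U\le\mu/2$ relevant heads.

If there are at least $\epsilon n/100$ relevant arrivals, then the first $\lceil\epsilon n/100\rceil$ of their coins show at most $\mu/2$ heads. That many independent coins have at least $\mu$ heads in expectation. So this event has probability at most $e^{-\mu/8}\le U^{-1}N^{-2}$.

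Take a union bound over the $U$ thresholds and the two axes. A quadrant's count then changes by at most $2\cdot\epsilon n/100$. ∎

A left endpoint of a leaf remains a left endpoint after later splits, and halving creates no new coordinate values. We can therefore store each coordinate as the rank of its leaf, updating the ranks when a leaf splits. A rank takes $O(\log K)$ bits. The shape of a trie takes $O(K)$ bits in preorder.

**Bounded counters.** If a starting coordinate of a walk in Lemma 5 exceeds $N^2$ in absolute value, we replace it by zero. An instance makes $O(N^2\log^2N)$ such draws. Each is replaced with probability at most $2\exp(-N^2/(16\log^4N))$. For large $N$, the rule therefore changes the execution with probability at most $N^{-2}$.

Each walk takes at most $N$ steps, so all its coordinates now fit in $O(\log N)$ bits. The transition probabilities are rationals with $\operatorname{polylog}N$ bits.

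**Theorem 5.** *On a $U\times U$ grid, BOT solves $\epsilon$-RectangleCount using*

$$O\big(\epsilon^{-1}(\log^2\epsilon^{-1}+\log U)+\log n\big)$$

*bits, where $n$ is the stream length.*

*Proof.* Let $n_0$ be the least power of two that is at least $\max\{N,100\mu/\epsilon\}$. Present each stream point $n_0$ times and divide the answers by $n_0$. This preserves relative errors and ensures that every query occurs at a time $t\ge n_0$.

Apply Lemma 6, and then apply Lemma 3 conditionally on the rounded input. Including the counter bound, each instance satisfies the hypothesis of Lemma 4 with

$$\eta=\frac{C\log N}N+\frac\epsilon{50}.$$

The resulting error is at most $\big(8/N+16C\log N/N+0.32\,\epsilon\big)t$. For a sufficiently large $N=\Theta(L/\epsilon)$, this is at most $\epsilon t$, and the failure probability is at most $\epsilon$.

For the space bound, note that $K=O(\epsilon^{-1}(L+\log U))$, so $\log K=O(L+\log\log U)$. The points and the halving workspace take $O(N(\log K+\log N))$ bits. The tries take $O(K)$ bits. The position counters and the current input take $O(\log n+\log n_0+\log U)$ bits. The total is

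$$O\big(\epsilon^{-1}(L^2+L\log\log U+\log U)+\log n\big).$$

Finally, $L\log\log U\le L^2+(\log\log U)^2=O(L^2+\log U)$. ∎

## 7 Optimality

We use the following published result.

**Theorem 6 (Wei and Yi [20], Section 3).** *There is a constant $c>0$ with the following property. For every sufficiently large power of two $m$, there is a family of $2^{\Omega(m\log m)}$ sets of $m$ points in the $m\times m$ grid, such that any two of the sets differ by at least $c\log m$ in the count of some rectangle.*

Their counting argument extends to randomized summaries. We include it to cover our range of parameters.

**Corollary 1.** *Let $U,n\ge\epsilon^{-2}$. Consider a summary that, with probability at least $2/3$, answers all rectangles within $\epsilon n$. It requires $\Omega(\epsilon^{-1}(L^2+\log U))$ bits. If it is a set of nonnegatively weighted points, it requires $\Omega(\epsilon^{-1}L)$ points.*

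*Proof.* Let $\mathcal F$ be a family of inputs of length $n$, any two of which differ by more than $2\epsilon n$ on some rectangle. Some fixing of the coins makes the summary correct on two thirds of $\mathcal F$. These inputs must have distinct summaries, so $\log|\mathcal F|-1$ bits are needed. We use two such families, padding each input to length $n$ with copies of a fixed point.

For the first family, let $m$ be the largest power of two with $c\log m/m>4\epsilon$. Then $m=\Theta(L/\epsilon)$ and $m\le\epsilon^{-2}$. Repeat each point of a set from Theorem 6 exactly $\lfloor n/m\rfloor$ times. This gives $\log|\mathcal F|=\Omega(L^2/\epsilon)$.

For the second family, choose any $k=\lfloor1/(5\epsilon)\rfloor$ positions in one grid row and repeat each $\lfloor n/k\rfloor>2\epsilon n$ times. This gives $\log|\mathcal F|=\log\binom Uk=\Omega(\epsilon^{-1}\log U)$.

Now suppose that the summary has at most $s\le\epsilon^{-2}$ weighted points. Use the first family for error $8\epsilon$, which lies in a grid of side at most $\epsilon^{-2}$. Round each coordinate up to the next value of this grid, discarding points beyond it. This preserves the counts of all grid quadrants. Then round each weight to a multiple of $\epsilon n/s$.

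The result takes $O(sL)$ bits and answers quadrants within $2\epsilon n$, hence rectangles within $8\epsilon n$. Therefore $sL=\Omega(L^2/\epsilon)$. ∎

Thus Theorem 4 is optimal. For $U,n\ge\epsilon^{-2}$, so is Theorem 5, up to its additive $O(\log n)$ term.

## 8 Extensions and Applications

### 8.1 Interval Queries with Late Arrivals

Suppose each item carries a timestamp and a value, and items arrive in any order. The frequency of a value during a time interval is a rectangle count, and so is its rank during that interval. Theorems 4 and 5 answer all such queries, with the interval given at query time. The error is $\epsilon$ times the total number of items.

### 8.2 Approximating Planar Distributions

Aistleitner, Bilyk and Nikolov [3] showed that every probability measure on the unit square can be approximated on rectangles by $m$ points with error $O(\log^{3/2}m/m)$. For the uniform measure, the optimal error is $\Theta(\log m/m)$, with the lower bound due to Schmidt [17]. The strawman already attains this order for every measure.

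**Corollary 2.** *For every Borel probability measure $\nu$ on the plane and every $m\ge2$, there is a multiset $P$ of $m$ points with $|P(R)/m-\nu(R)|=O(\log m/m)$ for all rectangles $R$.*

*Proof.* By the uniform law of large numbers, for some $j$ there is a sample of $2^jm$ points that approximates $\nu$ within $1/m$ on all rectangles. Halve it $j$ times with ALT. By Theorem 1, the additional normalized error is at most

$$\sum_{i\ge1}\frac{16\lceil\log(2^im)\rceil}{2^im}=O\Big(\frac{\log m}m\Big).\qquad∎$$

This corollary is close in spirit to the data structure of [20], although we have not seen it stated.

## 9 Discussion

We showed that randomized rectangle counting in the plane needs asymptotically no more space on a stream than offline, apart from counting the stream's length. Overflow records make a single halving accurate. Varying the height of the overflow hierarchy then makes the bias and the variance summable over all buffers.

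Three questions remain open. First, the optimal space of deterministic algorithms is unknown, since our reduction relies on random cancellation. Second, the method is specific to the plane: matching winners with losers in list order uses the fact that only one other axis exists. Third, our constants are large, and we have not evaluated the algorithm experimentally. A practical version would need better choices of $c_h$ and $g_h$.
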